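\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{principle}[theorem]{Principle}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\cO}{\mathcal O}\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}\newcommand{\cQ}{\mathcal Q}\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}\newcommand{\sQ}{\mathsf Q}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\GL}{GL}

\title{K\"ahler polarisations and projective moduli of sheaves}
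\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on a complex projective manifold of any dimension, the moduli space of torsion-free sheaves which are Gieseker semistable with respect to an arbitrary K\"ahler class is projective. This was known for rational classes, and for real ample classes in dimension at most three. The proof has parallels with the large volume analysis of $Z$-critical connections, and works with families of sheaves over a curve.
\end{abstract}

\section{Introduction}

Much of moduli theory is organised around one expectation.

\begin{principle}
\emph{The semistable objects of a stability condition are parametrised by a projective scheme.}
\end{principle}

For sheaves on a manifold polarised by an ample line bundle, this is the theorem of Gieseker, Maruyama and Simpson (see \cite{HL}). The definition of stability, like the Hermite--Einstein equation, needs only a K\"ahler class. Irrational classes also arise in purely algebraic problems: Schmitt found threefolds on which two rational polarisations are separated by a wall with no rational points \cite{Sch}. This leads to the following problem, the projective case of a question which goes back to Tyurin (see \cite{Tel,GRT}).

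\begin{question}\label{que}
Let $\omega$ be a K\"ahler class on a projective manifold $X$. Is there a projective moduli space of $\omega$-Gieseker semistable sheaves with a given Chern character?
\end{question}

The main earlier results are these.
\begin{itemize}
\item On a surface the walls are rational linear subspaces, so $\omega$ can be replaced by a rational class \cite{MW}.
\item Greb--Ross--Toma answered the question for real ample classes on threefolds, by using several ample line bundles at once \cite{GRT}.
\item For any K\"ahler class and sheaves of rank two, Greb--Toma constructed the moduli space as a proper algebraic space \cite{GT20}. The theory of Alper--Halpern-Leistner--Heinloth \cite{AHLH} extends this to every rank; see the survey \cite{PT}. These methods do not produce an ample line bundle.
\end{itemize}
As far as we know, projectivity was open in dimension four and above even for real ample classes. We answer Question \ref{que} in general. We also allow the Todd class in the Hilbert polynomial to be replaced by any real unipotent class $U$.

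\begin{theorem}\label{thm:main}
Let $X$ be a connected complex projective manifold, $\omega$ a K\"ahler class, $U$ a real unipotent class, and $v$ a Chern character of positive rank. The stack of $(\omega,U)$-semistable sheaves with Chern character $v$ has a good moduli space which is a projective scheme. Its closed points correspond to the polystable sheaves.
\end{theorem}

We take the notion of order of discrepancy from the study of $Z$-critical connections by Dervan--McCarthy--Sektnan, as presented in McCarthy's thesis \cite{McC,DMS}. There a slope semistable bundle is compared with its graded object near the large volume limit. The leading order problem is treated as solved. What remains is a contribution from each subbundle of the same slope, whose sign is fixed by stability at its \emph{order of discrepancy}. Obstructions from subvarieties disappear in the limit because $\omega^d$ is positive on them.

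A similar pattern appears in the degree of a determinant line bundle on a curve in the moduli space. A family over the curve has a canonical graded object, and the degree splits into three parts. The leading order part is non-negative and absorbs all errors. The steps of the filtration contribute with the right sign at their order of discrepancy. The graded pieces contribute positively, because $\omega^d$ is positive on subvarieties. We never need $\omega^d$ to be approximated by effective classes, and this is what allows $\omega$ to be transcendental.

Several other ideas are borrowed. Proving projectivity by the Nakai--Moishezon criterion is Koll\'ar's strategy, and Lemma \ref{lem:height} is a variant of his ampleness lemma \cite{Kol}. We use Faltings' characterisation of semistability \cite{Fal}. The base point free line bundles in Step 1 are those of Fogarty \cite{Fog}. Theorem \ref{thm:positivity} is similar in spirit to the positivity lemma of Bayer--Macr\`i \cite{BM}.

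\section{Preliminaries}

The theorem is classical for curves, so let $n=\dim X\ge2$. Fix a very ample line bundle $\cO(1)$ with class $H$. We write $K$ and $\eps$ for positive constants which may change from line to line. They depend only on the data fixed so far, and never on the curves or families under consideration.

\subsection{Gieseker stability}

Let $\cH=\bigoplus_j\cH^j$, where $\cH^j=H^{2j}(X,\QQ)\cap H^{j,j}$. Fix $U=1+U_1+\dots+U_n$ with $U_j\in H^{2j}(X,\RR)$. For $x\in\cH$ put
\[
\alpha_d(x)=\int_X\omega^d\,U\,x,\qquad P_x(k)=\sum_{d=0}^n\alpha_d(x)\frac{k^d}{d!},\qquad
\chi_l(x)=\int_X e^{lH}\Td(X)\,x .
\]
A function on $\cH$ is applied to a sheaf through its Chern character. We write $\rk x$ and $c_1(x)$ for the components of $x$ in $\cH^0$ and $\cH^1$.

\begin{definition}
A torsion-free sheaf $E$ is \emph{semistable} if $P_S(k)/\rk S\le P_E(k)/\rk E$ for $k\gg0$, for each subsheaf $0\ne S\subsetneq E$. It is \emph{stable} if these inequalities are strict. It is \emph{polystable} if it is semistable and a direct sum of stable sheaves.
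\end{definition}

\begin{remark}
The case $U=\Td(X)$ is $\omega$-Gieseker stability. In general this is asymptotic $Z$-stability in the sense of \cite{McC}, for the degenerate polynomial central charge $Z_k=i\alpha_nk^n/n!-\sum_{d<n}\alpha_dk^d/d!$.
\end{remark}

\subsection{The moduli space}

We use the following facts about bounded families of sheaves \cite[\S1.7]{HL}. A bounded family has finitely many Chern characters. Quotients of its members with finitely many Hilbert polynomials form a bounded family, as do their kernels. Direct summands of its members form a bounded family, since their regularity and their spaces of sections are bounded.

An effective $d$-cycle $Z$ satisfies
\begin{equation}\label{eq:mass}
\|[Z]\|\le K\,H^d\cdot Z,\qquad \omega^d\cdot Z\ge\eps\,H^d\cdot Z,
\end{equation}
because it defines a positive current. The members $E$ of a bounded family of torsion-free sheaves embed in sums of copies of a fixed $\cO(m_0)$. Any $S\subset E$ then embeds in $\cO(m_0)^{\rk S}$, so
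\begin{equation}\label{eq:DS}
c_1(S)=\rk(S)\,m_0H-D_S\quad\text{with $D_S$ effective.}
\end{equation}
Hence Grothendieck's lemma \cite[Lem.~1.7.9]{HL} holds for $\omega$ as it does for $H$: the saturated subsheaves $S\subset E$ with slope bounded below form a bounded family.

The next two results are essentially known \cite{GT17,GT20,Tom,PT}. We recall the arguments in the form we need.

\begin{lemma}\label{lem:bounded}
The torsion-free sheaves with a given Chern character and a given upper bound on the maximal $\omega$-slope form a bounded family.
\end{lemma}

\begin{proof}
Put $\omega_s=(1-s)\omega+sH$. Suppose such a sheaf $E$ has a filtration with torsion-free, $\omega_s$-slope stable factors $E_i$ of bounded $\omega_s$-slope. The Bogomolov inequality \cite{BS} gives
\[
\sum_i\frac{c_1(E_i)^2\,\omega_s^{n-2}}{\rk E_i}\ge2\ch_2(E)\,\omega_s^{n-2}\ge-K .
\]
By the Hodge index theorem the classes $c_1(E_i)$ are bounded, uniformly in $s$.

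Such a filtration exists for $s=0$. Slope stability is open in $s$ by \eqref{eq:DS}. Increase $s$ until some factor becomes strictly semistable, and refine by a Jordan--H\"older filtration. The new factors again have bounded slopes. After fewer than $\rk E$ refinements we reach $s=1$. So the maximal $H$-slope of $E$ is bounded, and \cite[Thm.~3.3.7]{HL} applies.
\end{proof}

\begin{proposition}\label{prop:moduli}
The stack $\cM$ of semistable sheaves with Chern character $v$ has a proper good moduli space $M$, whose closed points are the polystable sheaves. A flat family of semistable sheaves over a dense open subset of a smooth curve extends to one over the whole curve.
\end{proposition}

\begin{proof}
The stack is quasi-compact by Lemma \ref{lem:bounded}. It is open in the stack of coherent sheaves by Grothendieck's lemma, as in \cite[Prop.~2.3.1]{HL}. By \cite[\S7.3]{AHLH}, an open quasi-compact stack of semistable objects has a separated good moduli space whenever semistability is defined by an additive, locally constant function with values in a totally ordered group. Here the function is $F\mapsto\rk(v)P_F-\rk(F)P_v\in\RR[k]$.

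To extend a family, embed it generically in a sum of line bundles and saturate. The special fibre is then torsion-free. While it is unstable, make the elementary modification along its maximal destabilising subsheaf. Langton's argument \cite[Thm.~2.B.1]{HL} shows that this process stops, provided that the non-increasing sequence of reduced Hilbert polynomials of these subsheaves is eventually constant. The maximal slope of the special fibre does not increase. So by Lemma \ref{lem:bounded} and Grothendieck's lemma only finitely many polynomials occur. The extension property implies that $M$ is proper.
\end{proof}

\subsection{Families over a curve}

From now on $C$ is a smooth connected projective curve of genus $g$. A \emph{family} over $C$ is a coherent sheaf on $X\times C$ which is flat over $C$. We write $p$ for the projection to the parameter space, $q$ for the projection to $X$, and $E_t$ for the fibre over $t\in C$. For any coherent sheaf $E$ on $X\times C$ define
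\[
\delta(E)=q_*\ch(E)\in\cH .
\]
This class is additive in exact sequences, and is multiplied by the degree under a finite base change. Its rank is the degree of $E$ on a general curve $\{x\}\times C$. If $E$ is supported on finitely many fibres, then $\delta(E)=\ch(q_*E)$. For a line bundle $A$ on $C$ and general $t$, we have $\delta(E\otimes A)=\delta(E)+\deg(A)\ch(E_t)$. For a vector bundle $A$ on $C$, Grothendieck--Riemann--Roch gives
\begin{equation}\label{eq:GRR}
\ch Rq_*(E\otimes A)=\rk(A)\big(\delta(E)+(\mu(A)+1-g)\ch(E_t)\big),\qquad
\deg Rp_*E(l)=\chi_l(\delta(E)).
\end{equation}

Suppose $E$ is torsion-free. The Harder--Narasimhan filtrations of $E|_{\{x\}\times C}$, for general $x$, come from a filtration $0=E^0\subset\dots\subset E^h=E$ by saturated subsheaves. We call this the \emph{horizontal filtration}, and its slopes $s_1>\dots>s_h$ the \emph{horizontal slopes}. Put $\sigma(E)=s_1$. Evaluation at enough general points $x$ embeds $p_*E(l)$ in $\bigoplus_xE|_{\{x\}\times C}$, so
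\begin{equation}\label{eq:mumax}
\mu_{\max}(p_*E(l))\le\sigma(E).
\end{equation}

\begin{lemma}\label{lem:theta}
We have $\delta(E^j/E^{j-1})=s_j\ch(E^j_t/E^{j-1}_t)-\tau_j$, where $\tau_j$ is a positive rational multiple of the Chern character of a torsion sheaf on $X$, possibly zero.
\end{lemma}

\begin{proof}
Let $G=E^j/E^{j-1}$. A semistable bundle on a curve has no cohomology after tensoring with a suitable non-zero vector bundle $A$ \cite{Fal}. Apply this to $G|_{\{x\}\times C}$ for a general $x$. Then $\mu(A)=g-1-s_j$, and $Rq_*(G\otimes A)$ is generically zero. The sheaf $q_*(G\otimes A)$ is torsion-free, so it vanishes, and $R^1q_*(G\otimes A)$ is torsion. Now use \eqref{eq:GRR}.
\end{proof}

\section{Determinant line bundles}

\subsection{The order of discrepancy}

Let $r=\rk v$. Let $\cS$ be the set of non-zero direct summands of semistable sheaves with Chern character $v$. It is a bounded family of semistable sheaves, all with the same reduced Hilbert polynomial. We first replace the $\alpha_d$ by rational functions which make the same decisions at the same orders.

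\begin{lemma}\label{lem:rational}
There are linear maps $\eta_0,\dots,\eta_n\colon\cH\to\QQ$, with $\eta_n=\rk$, and a finite set $\Phi\subset\cH$ with the following properties. Put
\[
w_d=\frac{\eta_d(v)}{r}\rk-\eta_d .
\]
\begin{enumerate}[label=(\roman*)]
\item If $\dim F<d$ then $\eta_d(F)=0$. If $\dim F=d$ and $[F]$ is its support cycle, then $\eta_d(F)\ge\eps\,H^d\cdot[F]$.
\item $w_d(E)=0$ for all $E\in\cS$ and all $d$.
\item If $S$ is a saturated subsheaf of $E\in\cS$, then either $w_{n-1}(S)\ge\eps(1+|H^{n-1}\cdot c_1(S)|)$, or else $w_{n-1}(S)=0$ and $\ch S\in\Phi$.
\item In the second case of (iii), the first non-zero term of $w_{n-2}(S),\dots,w_0(S)$ is positive, if there is one. There is one if $E$ is stable and $0\neq S\ne E$.
\end{enumerate}
\end{lemma}

The position of the term in (iv) is the order of discrepancy of $S$.

\begin{proof}
Let $a_d=\alpha_d(v)\rk/r-\alpha_d$. Semistability says that $(a_{n-1}(S),\dots,a_0(S))$ is lexicographically non-negative. It is non-zero for $S$ as in the last sentence of (iv).

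For $d<n$ we take $\eta_d$ close to $\alpha_d$ and vanishing, as $\alpha_d$ does, on $\bigoplus_{j>n-d}\cH^j$. Then (i) follows from \eqref{eq:mass}. By \eqref{eq:DS} we have $w_{n-1}(S)\ge\eps H^{n-1}\cdot D_S-K$, uniformly for $\eta_{n-1}$ near $\alpha_{n-1}$. So there is a fixed $K_0$ such that the first case of (iii) holds whenever $H^{n-1}\cdot D_S>K_0$.

Let $\Phi$ consist of the Chern characters of the remaining saturated subsheaves, together with those of $\cS$. It is finite by Grothendieck's lemma. The conditions $a_d(x)=0$ which hold for $x\in\Phi$ say that $\alpha_d$ annihilates certain rational vectors. So we can choose a rational $\eta_d$ annihilating the same vectors, and close enough to $\alpha_d$ that $w_d$ and $a_d$ have the same sign at every element of $\Phi$.
\end{proof}

\subsection{Line bundles from Hodge classes}

The intersection pairing is non-degenerate on $\cH$. So any linear map $\eta\colon\cH\to\QQ$ is given by pairing with a Hodge class $\sum\eta^j$. This class is not known to be algebraic, so the usual determinant of cohomology is not available.

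\begin{lemma}\label{lem:hodge}
Let a reductive group $\Gamma$ act on a quasi-projective scheme $B$, and let $E$ be a linearised flat family on $X\times B$. Then a positive multiple of
\[
\lambda(\eta)=\sum_jp_*\big(\ch_{n+1-j}(E)\,\eta^j\big)\in H^2_\Gamma(B,\QQ)
\]
is the first Chern class of a linearised holomorphic line bundle on $B^{\mathrm{an}}$.
\end{lemma}

\begin{proof}
Work on the simplicial analytic space $B_\bullet=(\Gamma^i\times B)_i$. By the exponential sequence it suffices to show that $\lambda(\eta)$ maps to zero in $H^2(B_\bullet,\cO)$. The relative holomorphic de Rham complex $\Omega^\bullet$ of $X\times B_\bullet\to B_\bullet$ resolves $p^{-1}\cO$. Its hypercohomology is therefore $H^*(X,\CC)\otimes H^*(B_\bullet,\cO)$. Let $F^j$ be the image of the hypercohomology of $\Omega^{\ge j}$.

The first Chern class of a line bundle maps into $F^1$, through $d\log$. By the splitting principle, applied to a finite linearised locally free resolution, $\ch_i(E)$ maps into $F^i$. The Hodge class $\eta^j$ lies in $F^j$. So $\ch_{n+1-j}(E)\eta^j$ maps into $F^{n+1}=0$. The image of $\lambda(\eta)$ is the sum of the components of these classes in $H^{2n}(X,\CC)\otimes H^2(B_\bullet,\cO)$, so it vanishes.
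\end{proof}

For a family $E$ over a curve, $\lambda(\eta)$ has degree $\eta(\delta(E))$. If $B$ is projective and $\Gamma$ is trivial, GAGA shows that $\lambda(\eta)$ is the class of an algebraic $\QQ$-line bundle.

For large $l$, write $\cM=[R/\GL_N]$ in the usual way. Here $N=\chi_l(v)$, and $R$ is an open subscheme of the Quot scheme of $\cO(-l)^N$. The map $\pi\colon R\to M$ is a good quotient.

\begin{proposition}\label{prop:descent}
Let $w$ be a rational combination of the $w_d$. There is a $\QQ$-line bundle $\Lambda$ on $M$ which has degree $w(\delta(E))$ on every family $E$ in $\cM$ over a curve.
\end{proposition}

\begin{proof}
Let $L$ be a linearised line bundle on $R^{\mathrm{an}}$ given by Lemma \ref{lem:hodge} for $\eta=w$. A closed orbit corresponds to a polystable sheaf $\bigoplus F_i\otimes\CC^{n_i}$, with stabiliser $\prod\GL_{n_i}$. On the classifying space of the stabiliser, $\lambda(w)$ restricts to $\sum w(F_i)c_1(\CC^{n_i})$. This is zero by Lemma \ref{lem:rational}(ii). So the stabiliser acts trivially on the fibre of $L$.

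The map $\pi^{\mathrm{an}}$ is an analytic Hilbert quotient \cite{HMP}. In particular, it is locally Stein, invariant functions descend, and closed invariant analytic sets have closed image. Take a nowhere vanishing invariant section of $L$ on a closed orbit. Extend it to a saturated Stein neighbourhood and average over the unitary group. This gives an invariant trivialisation over the preimage of a smaller neighbourhood in $M$. Hence $L$ descends to $M^{\mathrm{an}}$. The descended bundle is algebraic by GAGA for proper algebraic spaces \cite{Hal}.
\end{proof}

\section{Positivity in the large volume limit}

The main work is the following estimate. For a family $E$ with fibres in $\cS$, put
\[
c(E)=\sigma(E)\rk p_*E(l)-\deg p_*E(l).
\]
This is non-negative by \eqref{eq:mumax}.

\begin{theorem}\label{thm:positivity}
For $l$ large there are a positive rational combination $w$ of $w_0,\dots,w_{n-1}$ and an $\eps>0$ with the following property. Every family $E$ over a curve with all fibres in $\cS$ satisfies $w(\delta(E))\ge0$. If the general fibre is stable, then $w(\delta(E))\ge\eps\,c(E)$.
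\end{theorem}

The proofs of this and of Theorem \ref{thm:main} are organised as follows.
\begin{enumerate}[label=Step \arabic*:,leftmargin=2cm]
\item Show that a rapidly increasing combination of the $\eta_d$ is ample on Quot schemes.
\item Extend the resulting inequality to families whose quotient is not flat.
\item Pass to the graded object of a family, and bound the error in applying Step 2 to its pieces by the leading order term.
\item Use stability at the order of discrepancy to control the steps of the filtration.
\item Verify the Nakai--Moishezon criterion on $M$.
\end{enumerate}

Let $\cB$ be the set of sheaves $F'/F$, where $F\subset F'\subset E\in\cS$ and $\ch F,\ch F'\in\Phi\cup\{0\}$. It is a bounded family. Fix $m$ such that each torsion-free $G\in\cB$ embeds in $\cO(m)^{\rk G}$. We consider
\[
u=\sum_{d=0}^nk_d\eta_d,\qquad k_0=1,\quad k_d\in\mathbb N .
\]
A statement holds \emph{for large weights} if it holds when $k_1$ is large, $k_2$ is large in terms of $k_1$, and so on. Finitely many such statements can be arranged at once. The integer $l$ is chosen before the weights, and is large enough that $\cS$ and $\cB$ are $l$-regular.

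\subsection{Step 1: Quot schemes}

Consider the finitely many Quot schemes of quotients of $\cO(m)^\rho$ whose kernel has the Chern character of a member of $\cB$ of rank $\rho$.

\begin{proposition}\label{prop:quot}
For $l$ large and for large weights, every family of quotients $\cQ$ given by a map from a curve to one of these Quot schemes satisfies $u(\delta(\cQ))\ge\eps\,\chi_l(\delta(\cQ))\ge0$.
\end{proposition}

\begin{proof}
A curve lifts to the normalisation of the reduced Quot scheme after a finite base change. So we may work on a component $\sQ$ of this normalisation, with universal quotient $\cQ$. Choose $l_0$ such that the fibres of $\cQ$ and of the kernel are $l_0$-regular, and $A_0(j)=\det p_*\cQ(j)$ is ample for $j\ge l_0$. In additive notation, put
\[
A_{d+1}(j)=A_d(j)-A_d(j-1).
\]

\emph{We claim that $A_d(j)$ is base point free for $d\le n$ and $j\ge l_0+n$.} Let $\Pi=H^0(X,\cO(1))^d$. The $d$ universal sections form a regular sequence on the pullback of $\cQ$ to $X\times\Pi\times\sQ$, since locally on $X$ they are linear coordinates on $\Pi$. Hence the Koszul complex on $\Pi\times\sQ$, with terms $\bigwedge^i\CC^d\otimes p_*\cQ(j-i)$, computes the derived direct image of a sheaf. It lies in non-positive degrees, so it is a resolution of a sheaf $\mathcal N$. We have $\det\mathcal N=A_d(j)$.

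Given $y\in\sQ$, choose $f\in\Pi$ which is a regular sequence on $\cQ_y$. The same argument applies to the fibre of the complex at $(f,y)$, so $\mathcal N$ is locally free there. Choose sections of $\cO(m+j)^\rho$ whose images form a basis of $\mathcal N$ at $(f,y)$. They define an injection of a trivial bundle into $\mathcal N$ with torsion cokernel. Its determinant is a rational section of $A_d(j)$, whose order along each prime divisor is the length of the cokernel. This section is regular by normality, and is non-zero at $(f,y)$. Restricting it to $\{f\}\times\sQ$ proves the claim.

Take $l>l_0+n$ and write $A_d=A_d(l)$. Let $\varphi_d$ be the morphism defined by $A_d$ for $d\le n$, and let $\varphi_{n+1}$ be constant. Given $C\to\sQ$, choose a line bundle $A$ on $C$ with no cohomology. Then $R^1q_*(\cQ\otimes A)=0$, since it is a quotient of $R^1q_*(\cO(m)^\rho\boxtimes A)=0$. By \eqref{eq:GRR},
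\[
\delta(\cQ)=\ch\mathcal G\quad\text{for the sheaf }\mathcal G=q_*(\cQ\otimes A),
\]
and $A_d\cdot C$ is the $d$th backward difference of $j\mapsto\chi(\mathcal G(j))$ at $j=l$.

For $d<n$ we have $A_d=A_d(l-1)+A_{d+1}$, and both terms are nef. So if $C$ is contracted by $\varphi_{d+1}$, all the differences of order greater than $d$ vanish, and $\dim\mathcal G\le d$. In that case $A_d\cdot C$ is the degree of the $d$-dimensional support cycle of $\mathcal G$. By Lemma \ref{lem:rational}(i),
\begin{equation}\label{eq:relnef}
\lambda(\eta_d)-\eps A_d\ \text{ is nef on the fibres of }\varphi_{d+1}.
\end{equation}

We show by induction that $u_d=\sum_{i\le d}k_i\lambda(\eta_i)$ is ample on the fibres of $\varphi_{d+1}$. For $d=0$ this follows from \eqref{eq:relnef}, as $A_0$ is ample. If $u_{d-1}$ is ample on the fibres of $\varphi_d$, then $u_{d-1}+KA_d$ is ample on $\sQ$ for some $K$. By \eqref{eq:relnef}, $u_d$ is ample on the fibres of $\varphi_{d+1}$ for every $k_d\ge K/\eps$. Thus $u_n=\lambda(u)$ is ample on $\sQ$, and $\lambda(u)-\eps A_0$ is nef for some $\eps>0$. Since $A_0\cdot C=\chi_l(\delta(\cQ))$, this is the required inequality.
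\end{proof}

\subsection{Step 2: Torsion in the special fibres}

The pieces of a graded object may have torsion in some fibres. An embedding into $\cO(m)^\rho$ then has a cokernel which is not flat.

\begin{proposition}\label{prop:nonflat}
The following holds for large weights. Let $G$ be a family over a curve with all fibres in $\cB$ and of rank $\rho$. If there is an injection $G\to\cO(m)^\rho\boxtimes\cO_C$, then $u(-\delta(G))\ge\eps\,\chi_l(-\delta(G))$.
\end{proposition}

\begin{proof}
Let $T$ be the $\cO_C$-torsion of the cokernel. Let $G'\supset G$ be its preimage, and $\cQ$ the flat quotient by $G'$. Then $-\delta(G)=\delta(\cQ)+\ch(q_*T)$. Proposition \ref{prop:quot} deals with $\cQ$. The fibres of $G'$ are kernels of points of our Quot schemes, so they are bounded.

Let $z$ be a local parameter at $t\in C$, and localise $T$ at $t$. There is an exact sequence
\[
0\to\ker(z|_T)\to G_t\to G'_t\to T/zT\to0 .
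\]
The layer $L_i=z^iT/z^{i+1}T$ is a quotient of $G'_t$. It has the same Chern character as $S_i=\ker(z|_{z^iT})$, which is a subsheaf of $G_t$. So $L_i\oplus(G_t/S_i)$ is a quotient of $G'_t\oplus G_t$ with the Chern character of $G_t$. It therefore lies in a fixed bounded family, and so does its summand $L_i$.

Only finitely many classes $\ch L_i$ can occur, over all curves and families. By Lemma \ref{lem:rational}(i), for large weights $u$ is positive on each non-zero one. Hence $u(L_i)\ge\eps\chi_l(L_i)$. Sum over $i$ and $t$.
\end{proof}

\subsection{Step 3: The graded object}

Let $E$ be a family with fibres in $\cS$, with horizontal filtration $E^j$. The leading order term of our degree is
\[
b=w_{n-1}(\delta(E)).
\]
For general $t$ the subsheaf $E^j_t\subset E_t$ is saturated. Lemma \ref{lem:theta} and summation by parts give
\begin{equation}\label{eq:b}
b=\sum_{j<h}(s_j-s_{j+1})\,w_{n-1}(E^j_t)+\sum_j\eta_{n-1}(\tau_j).
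\end{equation}
Every term is non-negative, by Lemma \ref{lem:rational}.

Keep only those $E^j$ with $w_{n-1}(E^j_t)=0$, and call the resulting filtration $0=F^0\subset\dots\subset F^e=E$. Put
\[
G_i=F^i/F^{i-1},\qquad \sigma_i=\sigma(G_i),\qquad \Delta_i=\sigma_i\ch(G_{i,t})-\delta(G_i).
\]
Then $\sigma_1>\dots>\sigma_e$. The sheaves $E/F^i$ are torsion-free, hence flat over $C$. So $F^i_t\subset E_t$ for every $t$, and all fibres of $G_i$ lie in $\cB$.

\begin{lemma}\label{lem:errors}
The horizontal slopes of $G_i$ lie in $[\sigma_i-Kb,\sigma_i]$, and
\[
|\rk\Delta_i|+|H^{n-1}\cdot c_1(\Delta_i)|\le Kb .
\]
\end{lemma}

\begin{proof}
Write $G_i=E^{j_2}/E^{j_1}$. By Lemma \ref{lem:theta},
\[
\Delta_i=\sum_{j_1<j<j_2}(s_j-s_{j+1})\ch(E^{j_2}_t/E^j_t)+\sum_{j_1<j\le j_2}\tau_j .
\]
For $j_1<j<j_2$ the first case of Lemma \ref{lem:rational}(iii) holds. So \eqref{eq:b} bounds $(s_j-s_{j+1})(1+|H^{n-1}\cdot c_1(E^j_t)|)$ by $Kb$. It also bounds $H^{n-1}\cdot c_1(\tau_j)\geq 0$ by $Kb$. Finally, $\ch E^{j_2}_t$ lies in the finite set $\Phi$.
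\end{proof}

\begin{proposition}\label{prop:pieces}
Fix weights as in Proposition \ref{prop:nonflat}. Then $u(\Delta_i)\ge\eps\,\chi_l(\Delta_i)-Kb$.
\end{proposition}

\begin{proof}
The inequality is homogeneous under finite base change, and $\Delta_i$ is unchanged when $G_i$ is twisted by a line bundle on $C$. So we may replace $G_i$ by a twist $G$ with $\sigma(G)=0$. Then $\delta(G)=-\Delta_i$. Put $\cV=p_*\mathcal Hom(G,\cO(m))$, a non-zero vector bundle on $C$ of bounded rank.

\emph{We claim that the Harder--Narasimhan slopes of $\cV$ lie in $[-Kb,Kb]$.} As $\cB$ is bounded, there is a presentation
\[
\cO(-m_2)\boxtimes W_2\to\cO(-m_1)\boxtimes W_1\to G\to0
\]
with fixed $m_1<m_2$ and with vector bundles $W_1,W_2$ on $C$. Fix a positive integer $a>m+m_2$. Let $Y\subset X$ be a general curve cut out by $n-1$ hypersurfaces of degree $a$. Then $Y$ is smooth and $G_Y=G|_{Y\times C}$ is torsion-free. By Kodaira vanishing, $H^0(X,\cO(j))\cong H^0(Y,\cO(j))$ for $j<a$. Computing $\mathcal Hom$ from the presentation, we find that
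\[
\cV=p_*\mathcal E,\qquad\text{where }\mathcal E=G_Y^\vee(m).
\]
The sheaf $\mathcal E$ is reflexive on the surface $Y\times C$, so it is locally free.

The horizontal slopes of $\mathcal E$ are at most $Kb$, so $\mu_{\max}(\cV)\le Kb$ as in \eqref{eq:mumax}. In the same way $p_*(\mathcal E^\vee\otimes\Omega_Y)$ has non-positive slopes. By relative duality it is the dual of $R^1p_*\mathcal E$, so $\deg R^1p_*\mathcal E\ge0$. Riemann--Roch now gives
\[
\deg\cV\ \ge\ \deg Rp_*\mathcal E=\ch_2(G_Y^\vee)+\chi(\cO_Y(m))\rk\Delta_i .
\]
Moreover
\[
\ch_2(G_Y^\vee)=\ch_2(G_Y^{\vee\vee})\ge\ch_2(G_Y)=-a^{n-1}H^{n-1}\cdot c_1(\Delta_i).
\]
So $\deg\cV\ge-Kb$ by Lemma \ref{lem:errors}. With the bound on $\mu_{\max}(\cV)$, this proves the claim.

Let $\rho=\rk G$, and fix any $s>Kb$, with $K$ as in the claim. Let $P\to C$ be the bundle of lines in $\cV^{\oplus\rho}$, with fibre class $f$. The direct image of $\cO_P(j)$ has slopes at most $jKb$, so $\cO_P(1)-sf$ is not pseudoeffective. By \cite{BDPP}, such a class is negative on a covering family of curves. These curves are not contained in fibres.

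Normalising a general one gives a finite cover $\nu\colon C'\to C$ and a line subbundle $L\subset\nu^*\cV^{\oplus\rho}$ with $\deg L>-s\deg\nu$. The claim also gives $\deg L<s\deg\nu$. A general point of $P$ is an injection $G_t\to\cO(m)^\rho$, up to scale. Hence the induced map
\[
\nu^*G\otimes L\to\cO(m)^\rho\boxtimes\cO_{C'}
\]
is injective. We have $-\delta(\nu^*G\otimes L)=\deg(\nu)(\Delta_i+s'\ch G_t)$ with $|s'|<s$. Apply Proposition \ref{prop:nonflat}, divide by $\deg\nu$, and let $s$ decrease to $Kb$. Since $\ch G_t$ lies in a finite set, the terms involving $s'$ contribute at most a constant multiple of $b$.
\end{proof}

\subsection{Step 4: The contribution of stability}

\begin{proof}[Proof of Theorem \ref{thm:positivity}]
Put $w'=\sum_{d<n}k_dw_d=u(v)\rk/r-u$. The classes $\ch F^i_t$ lie in the finite set $\Phi$. By Lemma \ref{lem:rational}(iv), for large weights the sign of $w'(F^i_t)$ is decided at the order of discrepancy. Thus $w'(F^i_t)\ge0$. If the general fibre of $E$ is stable, then $w'(F^i_t)\ge\eps$ for $0<i<e$. Fix weights for which this and Proposition \ref{prop:nonflat} hold.

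We have $\delta(E)=\sum_i(\sigma_i\ch G_{i,t}-\Delta_i)$. Summing by parts, and using Lemma \ref{lem:errors} and Proposition \ref{prop:pieces},
\begin{align*}
w'(\delta(E))&=\sum_{i<e}(\sigma_i-\sigma_{i+1})\,w'(F^i_t)+\sum_i\Big(u(\Delta_i)-\frac{u(v)}r\rk\Delta_i\Big)\\
&\ge\sum_{i<e}(\sigma_i-\sigma_{i+1})\,w'(F^i_t)+\eps\sum_i\chi_l(\Delta_i)-K_1b
\end{align*}
for a fixed positive integer $K_1$. Set $w=w'+K_1w_{n-1}$. This cancels the last term, so
\[
w(\delta(E))\ge\sum_{i<e}(\sigma_i-\sigma_{i+1})\,w'(F^i_t)+\eps\sum_i\chi_l(\Delta_i).
\]
By \eqref{eq:GRR} and \eqref{eq:mumax},
\[
\chi_l(\Delta_i)=\sigma_i\rk p_*G_i(l)-\deg p_*G_i(l)\ge0 .
\]
Hence $w(\delta(E))\ge0$. If the general fibre is stable, the first sum is at least $\eps(\sigma_1-\sigma_e)$. The second assertion then follows from
\[
c(E)=\sum_i(\sigma_1-\sigma_i)\chi_l(G_{i,t})+\sum_i\chi_l(\Delta_i)\le K(\sigma_1-\sigma_e)+\sum_i\chi_l(\Delta_i).\qedhere
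\]
\end{proof}

\subsection{Step 5: The Nakai--Moishezon criterion}

It remains to show that $c(E)$ measures how much a family moves in $M$. Let $W\subset M$ be an integral closed subspace of positive dimension. Choose a birational morphism $\widetilde W\to W$ from a smooth projective variety $\widetilde W\subset\mathbb P^J$, with hyperplane class $A$.

\begin{lemma}\label{lem:height}
There are a dense open set $W^\circ\subset W$, over which $\widetilde W\to W$ is an isomorphism, and a constant $K$ with the following property. If $E$ is a family in $\cM$ over a curve $C$ whose general fibre is polystable and lies in $W^\circ$, then $A\cdot C\le K\,c(E)$.
\end{lemma}

\begin{proof}
The polystable locus of $R$ is constructible, being the image of finitely many direct sum maps. So for small $W^\circ$, the closed orbits over $W^\circ$ form an irreducible, invariant, locally closed subvariety $R_W\subset R$. For $l'\gg l$, embed the Quot scheme by Pl\"ucker coordinates in the Grassmannian of $N'$-dimensional quotients of $\CC^N\otimes H^0(\cO(l'-l))$, where $N'=\chi_{l'}(v)$. The degree $a$ part of the homogeneous coordinate ring of $\overline{R_W}$ is a polynomial representation of $\GL_N$ of degree $aN'$.

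Let $I$ be the space of $(J+1)$-tuples of degree $a$ elements which are proportional to the invariant rational map $\overline{R_W}\dashrightarrow\widetilde W\subset\mathbb P^J$. It is a polynomial representation of degree $aN'$, and it is non-zero for some $a$. Its base locus is invariant. After shrinking $W^\circ$, it misses $R_W$.

Put $V=p_*E(l)$ and $V'=p_*E(l')$, and let $I(V)$ be the bundle associated to $V$ and $I$. Evaluation gives a non-zero map $I(V)\to(\det V')^a\otimes\CC^{J+1}$. Its image lies in the line subbundle $(\det V')^a\otimes\cO(-A)$. Since $I(V)$ is a summand of a sum of copies of $V^{\otimes aN'}$,
\[
aN'\mu_{\min}(V)\le a\deg V'-A\cdot C .
\]
By \eqref{eq:mumax}, $\deg V'\le N'\sigma(E)$ and $\mu_{\min}(V)\ge\sigma(E)-c(E)$. Hence $A\cdot C\le aN'c(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Lambda$ be the $\QQ$-line bundle given by Proposition \ref{prop:descent} for the function $w$ of Theorem \ref{thm:positivity}. Any irreducible curve in $M$ is dominated by a curve $C$ carrying a family of semistable sheaves, by Proposition \ref{prop:moduli}. So $\Lambda$ is nef.

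Let $W$ be as above, and take an irreducible curve in $\widetilde W$ meeting $W^\circ$. On a dense open subset of a finite cover $C$, it is given by a direct sum of families of stable sheaves. Extend each summand to a family $E_i$ of semistable sheaves over $C$. After a further base change and twisting, we may assume that $\sigma(E_i)=0$ for all $i$. Then $E=\bigoplus E_i$ is a family in $\cM$, the fibres of each $E_i$ lie in $\cS$, and $c(E)=\sum c(E_i)$. Theorem \ref{thm:positivity} and Lemma \ref{lem:height} give
\[
\Lambda\cdot C=\sum_iw(\delta(E_i))\ge\eps\,c(E)\ge\eps_W\,A\cdot C ,
\]
where $\eps_W>0$ does not depend on the curve.

Thus $\Lambda-\eps_WA$ is non-negative on every covering family of curves in $\widetilde W$, and is pseudoeffective by \cite{BDPP}. So $\Lambda$ is nef and big on $\widetilde W$, and $\Lambda^{\dim W}\cdot W>0$. A line bundle on a proper algebraic space which has positive top degree on every integral closed subspace is ample \cite[Thm.~3.11]{Kol}. Therefore $M$ is a projective scheme.
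\end{proof}

\section{Future directions}

Our weights $k_d$ are chosen one after another, and we have no control of their growth. The natural choice is $k_d=k^d/d!$ with the functions $\alpha_d$. This corresponds to the class of the symplectic form for which Leung's almost Hermite--Einstein equation is a moment map \cite{Leu}. We have not shown that this particular class is positive on $M$ for $k\gg0$.

The argument uses an ample line bundle on $X$ throughout, so it says nothing about non-projective K\"ahler manifolds. It also does not treat pure sheaves of lower dimension, where the embeddings of Step 3 would need a replacement.

\end{document}
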